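\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[a4paper,centering]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\R{\mathbb{R}}
\def\C{\mathcal{C}}
\def\E{\mathcal{E}}
\def\F{\mathcal{F}}
\def\J{\mathcal{J}}
\def\K{\mathcal{K}}
\def\HH{\mathsf{H}}
\def\MM{\mathsf{M}}
\def\m{\mathfrak{m}}
\def\eps{\epsilon}

\begin{document}

\title[The honeycomb conjecture for Lane--Emden partitions]{On the honeycomb conjecture\\ for Lane--Emden partitions with arbitrary cells}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Lambda_q(E)$ be the least Dirichlet integral of a function in $H^1_0(E)$ with unit $L^q$ norm. For every sufficiently large fixed $q$, we show that the hexagonal honeycomb asymptotically minimizes both the sum and the maximum of $\Lambda_q$ over $k$ disjoint open subsets of a planar domain. Nothing is assumed on the shape, size or topology of the cells. The result comes from a sharp inequality, valid for each $k$, in which the honeycomb is the only case of equality. We also show that in a nearly optimal partition almost all cells are nearly regular hexagons, and we obtain the corresponding inequality for products of conformal radii. The exponent $q=2$, which is the Caffarelli--Lin conjecture, is not reached.
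\end{abstract}
\maketitle

\section{Introduction}

Let $\Omega\subset\R^2$ be a bounded Lipschitz open set. We ask how $k$ disjoint open cells should be arranged in $\Omega$ when the cost of a cell is
\[
\Lambda_q(E)=\min\Big\{\int_E|\nabla u|^2\ :\ u\in H^1_0(E),\ \|u\|_{L^q}=1\Big\}.
\]
If $\C_k(\Omega)$ is the class of all such arrangements, the two natural problems are
\begin{align}
m_k(\Omega)&=\inf\Big\{\sum_{i=1}^k\Lambda_q(E_i):\{E_i\}\in\C_k(\Omega)\Big\},\label{f:sum}\\
M_k(\Omega)&=\inf\Big\{\max_{i}\Lambda_q(E_i):\{E_i\}\in\C_k(\Omega)\Big\}.\label{f:max}
\end{align}
The honeycomb conjecture says that for large $k$ one cannot do better than to fill $\Omega$ with equal regular hexagons. Since $\Lambda_q(tE)=t^{-4/q}\Lambda_q(E)$, this means
\begin{equation}\label{f:conj}
\lim_{k\to\infty}\frac{|\Omega|^{2/q}}{k^{1+2/q}}\,m_k(\Omega)=\lim_{k\to\infty}\frac{|\Omega|^{2/q}}{k^{2/q}}\,M_k(\Omega)=\Lambda_q(H),
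\end{equation}
where $H$ is the regular hexagon of unit area.

For $q=2$ the cost is the first Dirichlet eigenvalue $\lambda_1$, and \eqref{f:conj} was conjectured by Caffarelli and Lin \cite{CL} and by van den Berg (see \cite{HHT}). For $q>2$ the minimizers defining $\Lambda_q$ are multiples of ground states of the Lane--Emden equation $-\Delta u=u^{q-1}$. Optimal partitions for these ground states were introduced by Conti, Terracini and Verzini \cite{CTV} in connection with strongly competing systems.

For \emph{convex} cells, Bucur, Fragal\`a, Velichkov and Verzini \cite{BFVV} reduced statements like \eqref{f:conj} to inequalities for polygons, in the spirit of Fejes T\'oth \cite{FT}. In this way they settled the Cheeger constant and the logarithmic capacity; the Robin problem followed in \cite{BFrobin}. The polygonal inequalities for $\Lambda_q$ have recently been proved by Wang \cite{Wang} for $1\le q\le2$, by Bogosel, Bucur and Fragal\`a \cite{BBF} for $q=1$, and by Li \cite{Li} for $q=2$. Li also deduces the honeycomb bound for convex polygonal tilings.

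Without convexity, the honeycomb is optimal for the perimeter \cite{Hales} and for the largest Cheeger constant \cite{BFcheeger}. Both results rest on the hexagonal isoperimetric inequality of Hales. For $q=2$ the first limit in \eqref{f:conj} exists \cite{GL,Cen}, and the lower bound on $M_k$ given by the Faber--Krahn inequality is not sharp \cite{Bou,Ste}. As far as we know, the value of the limit has not been determined for any $q$.

We prove \eqref{f:conj}, with arbitrary cells, for all $q$ above an absolute constant. The proof never uses the boundaries of the cells. When $q$ is large, the ground state of a cell concentrates near a point, and we compare the partition with the Voronoi tessellation of these points. Two adjacent Voronoi triangles are mirror images of each other, so the mixed Green functions of the triangles fit together into a calibration. This settles the limit problem $q=\infty$, where the cost is given by the conformal radius. For finite $q$ the calibration has an error of order $e^{-cq}$ per cell. The main work is to remove this error completely, uniformly in the number of cells.

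The inequality for triangles that we use goes back to Solynin's solution of the P\'olya--Szeg\H o problem for the conformal radius \cite{Sol}. The signed functions $u_i-\sum_{j\ne i}u_j$ come from \cite{CTV}. A different calibration on Voronoi triangles is used by Muratov and Simon \cite{MS} for Wigner crystallization. Concentration of ground states in a fixed smooth domain is due to Ren and Wei \cite{RW} and to Adimurthi and Grossi \cite{AG}; here we need a version that is uniform over all open sets.

The results are stated in Section \ref{s:main}. The limit problem is treated in Section \ref{s:radius}. In Section \ref{s:theorems} the other theorems are derived from one proposition, which is proved in Section \ref{s:prop}. Two computations are left to the Appendix.

\section{Main results}\label{s:main}

We keep the following notation:
\begin{itemize}
\item $\Omega$ is a bounded Lipschitz open subset of $\R^2$;
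\item $H$ is the open regular hexagon of unit area centred at the origin;
\item a \emph{honeycomb} is a tiling of the plane by congruent regular hexagons.
\end{itemize}

\begin{definition}
A \emph{$k$-cluster} is a family of $k$ nonempty, bounded, pairwise disjoint open sets, and $\C_k(\Omega)$ is the class of $k$-clusters contained in $\Omega$. A $k$-cluster is \emph{periodic, with period area $S$}, if the translates of its cells by some lattice of covolume $S$ are pairwise disjoint.
\end{definition}

There is an absolute constant $q_0$ such that the next three theorems hold for every $q\ge q_0$.

\begin{theorem}\label{t:asym}
The honeycomb conjecture \eqref{f:conj} is true. More precisely,
\[
\frac{|\Omega|^{2/q}}{k^{1+2/q}}\,m_k(\Omega)=\Lambda_q(H)+O(k^{-1/2}),\qquad
\frac{|\Omega|^{2/q}}{k^{2/q}}\,M_k(\Omega)=\Lambda_q(H)+O(k^{-1/2}).
\]
\end{theorem}

\begin{theorem}\label{t:exact}
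Let $k\ge1$, and let $\{E_i\}$ be a periodic $k$-cluster with period area $k$, or a $k$-cluster contained in the union of $k$ closed tiles of a honeycomb with tiles of unit area. Then
\[
\prod_{i=1}^k\Lambda_q(E_i)\ \ge\ \Lambda_q(H)^k .
\]
Equality holds only if the cells are, up to null sets, tiles of one honeycomb with tiles of unit area.
\end{theorem}

\begin{theorem}\label{t:crystal}
For each $k$ let $\{E_i^k\}\in\C_k(\Omega)$ have energy $(1+o(1))m_k(\Omega)$ in \eqref{f:sum}, or $(1+o(1))M_k(\Omega)$ in \eqref{f:max}. Then there are regular hexagons $H_i^k$ of area $|\Omega|/k$ such that
\[
\lim_{k\to\infty}\ \sum_{i=1}^k|E_i^k\,\triangle\, H_i^k|=0 .
\]
\end{theorem}

\begin{remark}
\begin{itemize}
\item[(i)] The exponent $q$ is fixed in these statements, and the constant $\Lambda_q(H)$ is exact. We do not compute $q_0$.
\item[(ii)] Theorem \ref{t:crystal} is a convergence statement of the kind anticipated for convex cells in \cite[Section 2]{BFVV}.
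\item[(iii)] The argument does not give the case $q=2$. A first eigenfunction is spread over its cell, so the error terms that we absorb in Section \ref{s:prop} are no longer small.
\end{itemize}
\end{remark}

\subsection{The Lane--Emden energy}
The least value of $\frac12\int|\nabla u|^2-\frac1q\int|u|^q$ among nontrivial solutions $u\in H^1_0(E)$ of $-\Delta u=|u|^{q-2}u$ is
\[
\mathsf c_q(E)=\Big(\frac12-\frac1q\Big)\Lambda_q(E)^{q/(q-2)} .
\]
Our lower bounds hold for the geometric mean of the costs, hence for any positive power of $\Lambda_q$. This solves the partition problem of \cite{CTV} asymptotically, for large pure powers.

\begin{corollary}\label{c:LE}
For $q\ge q_0$,
\[
\lim_{k\to\infty}\frac{|\Omega|^{2/(q-2)}}{k^{q/(q-2)}}\inf\Big\{\sum_{i=1}^k\mathsf c_q(E_i):\{E_i\}\in\C_k(\Omega)\Big\}=\mathsf c_q(H).
\]
\end{corollary}

\subsection{The conformal radius}
If $p$ is a point of a bounded open set $E$, the Green function of $E$ with pole $p$ equals $\log(r(E,p)/|x-p|)+o(1)$ near $p$. The number $r(E,p)$ is the inner radius, which is the conformal radius when $E$ is simply connected.

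\begin{theorem}\label{t:radius}
If $\{E_i\}$ is a periodic $k$-cluster with period area $k$, and $p_i\in E_i$, then
\[
\prod_{i=1}^k r(E_i,p_i)\le r(H,0)^k .
\]
\end{theorem}

\section{Proof of Theorem \ref{t:radius}}\label{s:radius}

In the proofs we use the hexagon $\HH=H/r(H,0)$, which has conformal radius $1$. We write $A$ for its area, $v^0\in\R^{12}$ for the list of its vertices, and $g_0$ for its Green function with pole $0$. We set
\[
D(u;O)=\frac1{2\pi}\int_O|\nabla u|^2,
\]
and omit $O$ when it is the whole domain of $u$. The mean of $u$ on $\partial B_r$ is $\bar u(r)$. The letters $C,c$ denote positive absolute constants.

Let $V$ be a convex $n$-gon with $0$ in its interior. The segments from $0$ to the vertices cut $V$ into triangles $\Delta_l$, with bases $\Sigma_l\subset\partial V$ and angles $\pi a_l$ at $0$. Thus $\sum a_l=2$. Let $g_{\Delta_l}$ be the harmonic function in $\Delta_l$ which vanishes on $\Sigma_l$, has zero normal derivative on the other two sides, and equals $\log(\varrho_l/|x|)+o(1)$ at $0$, for some $\varrho_l>0$. It is computed in Lemma \ref{l:triangle}. We define
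\[
\xi_V=\nabla g_{\Delta_l}\ \text{ in }\Delta_l,\qquad
d\sigma_V=\frac{|\xi_V|}{2\pi}\,ds\ \text{ on }\partial V,\qquad
\m(V)=\sum_l\frac{a_l}2\log\varrho_l .
\]
By symmetry $\xi_\HH=\nabla g_0$, $\m(\HH)=0$, and $\sigma_\HH$ is the harmonic measure of $\HH$ at $0$.

Green's formula gives, for $\varphi\in H^1(V)$ smooth near $0$,
\begin{equation}\label{f:green}
\frac1{2\pi}\int_{\Delta_l}\xi_V\cdot\nabla\varphi=\frac{a_l}2\,\varphi(0)-\int_{\Sigma_l}\varphi\,d\sigma_V .
\end{equation}
Now let $g+\log|x|$ belong to $H^1(V)$ and be harmonic near $0$, with value $\gamma$ at $0$. Put $D^\circ(g)=\lim_{t\to0}[D(g;V\setminus B_t)+\log t]$. Up to $o(1)$, the integrals of $|\xi_V|^2/2\pi$ and $\xi_V\cdot\nabla g/2\pi$ over $V\setminus B_t$ are $\m(V)-\log t$ and $\gamma-\log t-\int g\,d\sigma_V$. Therefore
\begin{equation}\label{f:square}
\frac1{2\pi}\int_V|\nabla g-\xi_V|^2=D^\circ(g)-2\gamma+2\int_{\partial V}g\,d\sigma_V+\m(V).
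\end{equation}

\begin{lemma}\label{l:geo}
There is $\kappa>0$ such that
\[
G(V):=\frac12\Big(\frac{|V|}A-1\Big)-\m(V)+\kappa(n-6)
\]
satisfies $G(V)\ge0$ and $\m(V)\le1+G(V)$. If $G(V)\le c$, then $n=6$ and, after a rotation, the list $v$ of vertices of $V$ satisfies $|v-v^0|^2\le C\,G(V)$.
\end{lemma}

\begin{proof}
By Lemma \ref{l:triangle}, $|\Delta_l|=\frac\pi2a_l\varrho_l^2e^{\delta(a_l)+\mathsf s_l}$ with $\mathsf s_l\ge0$. In particular $A=\pi e^{\delta(1/3)}$. Put
\[
y_l=\frac{2|\Delta_l|}{a_lA},\qquad \chi(a)=\frac{a\,\delta(a)}4,\qquad \kappa=\tfrac13\chi'(\tfrac13)-\chi(\tfrac13).
\]
The power series of $\chi$ has nonnegative coefficients and starts with a positive multiple of $a^4$, so $\kappa>0$. We have $2\log\varrho_l=\log y_l-\delta(a_l)-\mathsf s_l+\delta(\frac13)$, and hence
\[
G(V)=\sum_l\frac{a_l}4\big(y_l-1-\log y_l+\mathsf s_l\big)+\sum_l\Big(\chi(a_l)-\chi(\tfrac13)-\chi'(\tfrac13)(a_l-\tfrac13)\Big).
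\]
All terms are nonnegative. The bound on $\m$ follows from $\log y\le1+(y-1-\log y)$ and $\delta(\frac13)<1$.

The last sum is at least $c\sum(a_l-\frac13)^2$, which is bounded away from zero if $n\ne6$. So if $G(V)$ is small, then $n=6$. In that case $a_l-\frac13$, $y_l-1$ and, by Lemma \ref{l:triangle}, the difference of the base angles of $\Delta_l$ are all $O(\sqrt{G(V)})$. These quantities determine $V$ up to a rotation.
\end{proof}

Consider a periodic $k$-cluster with period area $S$, together with its translates. Suppose that distinct points $p_i$ are attached to the cells, periodically. Let $V_i$ be their Voronoi polygons, each taken with origin $p_i$. Sums over $i$ run over one period. We have $\sum|V_i|=S$, and Euler's formula on the torus gives $\sum(n_i-6)\le0$. Thus
\begin{equation}\label{f:euler}
\sum_i\m(V_i)+\sum_iG(V_i)\le\frac12\Big(\frac SA-k\Big).
\end{equation}

The two triangles based on a common side of $V_i$ and $V_j$ are mirror images, so $\sigma_{V_i}=\sigma_{V_j}$ on that side. Given a periodic family of functions $u_i\ge0$ vanishing outside $E_i$, put $\hat u_i=u_i-\sum_{j\ne i}u_j$, where $j$ runs over all other cells of the plane. Then $|\nabla\hat u_i|^2=\sum_j|\nabla u_j|^2$, and $\hat u_i+\hat u_j\le0$ for $i\ne j$. It follows that
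\begin{equation}\label{f:gap}
-2\sum_i\int_{\partial V_i}\hat u_i\,d\sigma_{V_i}=\sum_iP_i,\qquad
P_i:=\sum_{j\ne i}\int_{\partial V_i\cap\partial V_j}|\hat u_i+\hat u_j|\,d\sigma_{V_i}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{t:radius}]
Dilate so that $S=kA$. Let $u_i$ be the Green function of $E_i$ with pole $p_i$, and let $r_i=r(E_i,p_i)$. Apply \eqref{f:square} to $g=\hat u_i$ on $V_i$. Here $\gamma=\log r_i$. Moreover $D(u_i;\R^2\setminus B_t(p_i))=\log(r_i/t)+o(1)$, so the terms $D^\circ(\hat u_i)$ add up to $\sum\log r_i$. By \eqref{f:gap} and \eqref{f:euler} we get $\sum\log r_i\le\sum\m(V_i)\le0$.
\end{proof}

\section{Proof of Theorems \ref{t:asym}, \ref{t:exact} and \ref{t:crystal}}\label{s:theorems}

Put
\[
\F(E)=\frac q4\log\frac{q\,\Lambda_q(E)}{8\pi e},\qquad\text{so that}\qquad\F(tE)=\F(E)-\log t .
\]
For a cluster and $\eta>0$, let $N_\eta$ be the number of cells $E_i$ such that $|\HH'\setminus E_i|>\eta$ for every hexagon $\HH'$ congruent to $\HH$. The three theorems follow from one inequality.

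\begin{proposition}\label{p:key}
There is $q_0$ with the following property. For $q\ge q_0$ and $\eta>0$ there is $c_{q,\eta}>0$ such that every periodic $k$-cluster with period area $S$ satisfies
\begin{equation}\label{f:key}
\mathcal D:=\sum_{i=1}^k\big(\F(E_i)-\F(\HH)\big)+\frac12\Big(\frac SA-k\Big)\ \ge\ c_{q,\eta}\,N_\eta .
\end{equation}
\end{proposition}

Suppose that a $k$-cluster lies in the union of $k'$ closed tiles of a honeycomb made of copies of $\HH$. Repeat it along a sparse sublattice of the honeycomb, and use all the remaining tiles as additional cells. Then \eqref{f:key} gives
\begin{equation}\label{f:finite}
\frac q4\sum_{i=1}^k\log\frac{\Lambda_q(E_i)}{\Lambda_q(\HH)}+\frac{k'-k}2\ \ge\ c_{q,\eta}\,N_\eta .
\end{equation}

\begin{proof}[Proof of Theorem \ref{t:exact}]
After a dilation, the inequality is \eqref{f:key} with $S=kA$, or \eqref{f:finite} with $k'=k$. In case of equality $N_\eta=0$ for all $\eta$, so each cell contains a copy of $\HH$ up to a null set. By comparing areas, the cells of the periodic cluster coincide with these copies up to null sets, and the copies tile the plane.
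\end{proof}

\begin{proof}[Proof of Theorem \ref{t:asym} and Corollary \ref{c:LE}]
Let $t=(kA/|\Omega|)^{1/2}$. Since $\Omega$ is Lipschitz, $t\Omega$ is covered by $k'=k+O(\sqrt k)$ tiles. By \eqref{f:finite}, the geometric mean of the costs of any $k$-cluster in $t\Omega$ is at least $(1-O(k^{-1/2}))\Lambda_q(\HH)$. This gives the lower bounds. The upper bounds hold because $t'\Omega$ contains $k$ tiles for some $t'=t(1+O(k^{-1/2}))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:crystal}]
Dilate by the same factor $t$. By Theorem \ref{t:asym} and $\log x\le x-1$, the left side of \eqref{f:finite} is $o(k)$. Hence $N_\eta=o(k)$ for each $\eta$. Choose copies $\HH_i$ of $\HH$ minimizing $|\HH_i\setminus E_i|$. Since $\sum|E_i|\le kA$,
\[
\sum_i|E_i\triangle\HH_i|\le2\sum_i|\HH_i\setminus E_i|\le2\eta k+2AN_\eta .
\]
Divide by $t^2$, let $k\to\infty$, and then let $\eta\to0$.
\end{proof}

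\section{Proof of Proposition \ref{p:key}}\label{s:prop}

In this section $q$ is large, and $C,c$ do not depend on $q$. The symbol $\vartheta$ stands for a bound of the form $Ce^{-cq}$, which may change from line to line. Let
\[
F(t)=\Big(\frac{4e\,t_+}q\Big)^q .
\]
Maximizing $t^{q-m}e^{-4t}$ gives
\begin{equation}\label{f:F}
0\le F^{(m)}(t)\le(4e)^me^{4t}\qquad(t\in\R,\ 0\le m\le3).
\end{equation}
Optimizing over multiples of $u$ shows that
\[
\F(E)=\min_{u\in H^1_0(E)}\Big\{D(u)-\frac12\log\int F(u)\Big\}.
\]
We call a minimizer $u$ a \emph{ground state} of $E$, and extend it by zero. It is nonnegative and satisfies
\begin{equation}\label{f:EL}
D(u)=\frac q4,\qquad\|u\|_q=\frac{q}{4\sqrt e}\,e^{-2\F(E)/q},\qquad
-\Delta u=\frac{\pi F'(u)}{2\int F(u)}=\Lambda_q(E)\frac{u^{q-1}}{\|u\|_q^{q-2}}\ \text{ in }E.
\end{equation}

\subsection{Stability for the disc}
Let $W$ be a radially decreasing ground state of $B_1$, continued by $-\log|x|$ outside $B_1$. Put
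\[
\MM=\int F(W),\qquad\rho=\frac{F'(W)}{4\MM},\qquad\|\phi\|_*=\|\nabla\phi\|_{L^2(\R^2)}+\Big|\int\rho\,\phi\Big| .
\]
Let $w_\infty(y)=-\frac12\log(1+|y|^2)$ and $\mu(y)=\pi^{-1}(1+|y|^2)^{-2}$. The measure $\mu\,dy$ is the normalized area of the sphere in stereographic coordinates. The next lemma is proved in the Appendix.

\begin{lemma}\label{l:bubble}
We have $-\Delta W=2\pi\rho$ in $\R^2$, $\int\rho=1$ and $\int\rho W=q/4$. There is $\eps\in[e^{-q/3},e^{-q/5}]$ such that, with $x=\eps y$ and $w(y)=W(x)-W(0)$:
\begin{itemize}
\item[(i)] $|W-q/4|\le C\log(2+|y|)$ and $\eps^2e^{4W}/\MM\le C(1+|y|)^{-3}$;
\item[(ii)] as $q\to\infty$, $\eps^2e^{4W}/\MM\to\mu$ and $\eps^2F^{(m)}(W)/\MM\to4^m\mu$ pointwise in $y$, for $m\le2$;
\item[(iii)] the gradients of $w-w_\infty$, $\partial_l(w-w_\infty)$ and $y\cdot\nabla(w-w_\infty)$ tend to $0$ in $L^2(\R^2)$;
\item[(iv)] the norm $\|\phi\|_*$ is uniformly equivalent to $\|\nabla\phi\|_2+|\bar\phi(\eps)|$. If $\|\phi\|_*\le1$ and $d\nu=(1+|y|)^{-5/2}dy$, then
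\[
\int e^{L|\phi|}\,d\nu\le C_L\quad(L>0),\qquad|\bar\phi(t)|\le C\sqrt{1+\log(t/\eps)}\quad(t\ge\eps).
\]
\end{itemize}
\end{lemma}

Let $X$ be the set of $u\in H^1_{\rm loc}(\R^2)$ which equal $\gamma-\log|x-x_0|$ near infinity, for some $\gamma$ and $x_0$. On $X$ define
\[
\E(u)=\lim_{t\to\infty}\big[D(u;B_t)+2\bar u(t)+\log t\big],\qquad
\J(u)=\E(u)-\frac12\log\int F(u)-\F(B_1).
\]
The functional $\J$ is invariant under $u\mapsto u(x_0+R\,\cdot)$, $R>0$. An integration by parts gives
\begin{equation}\label{f:J}
\J(W+\phi)=D(\phi)+2\int\rho\,\phi-\frac12\log\Big(\frac1\MM\int F(W+\phi)\Big).
\end{equation}

We use the following theorem of Gui and Moradifam \cite{GM}: if $\phi\in H^1(S^2)$ and the measure $e^{4\phi}\mu$ has its centre of mass at the centre of the sphere, then
\begin{equation}\label{f:GM}
\log\int e^{4\phi}\mu\le4\int\phi\,\mu+D(\phi).
\end{equation}
Its use for the stability of Onofri's inequality is known, see \cite{Car}. The second step below follows the scheme of Bianchi and Egnell \cite{BE}.

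\begin{lemma}\label{l:stab}
If $u\in X$ and $\J(u)\le c$, then $\|u(x_0+R\,\cdot)-W\|_*^2\le q\,\J(u)$ for some $x_0$ and $R$. In particular $\J\ge0$ on $X$. Moreover $\F(B_1)\to-\frac12\log(\pi e)$ as $q\to\infty$.
\end{lemma}

\begin{proof}
It suffices to prove the inequality eventually along any sequence with $q\to\infty$ and $\limsup\J(u)\le0$.

\emph{Step 1.} Put $\mathcal O(u)=\E(u)-\frac12\log\int e^{4u}+\frac12\log(\pi e)$. This functional is invariant under translations, dilations and addition of constants, and
\[
\mathcal O(w_\infty+\phi)=D(\phi)+2\int\phi\,\mu-\frac12\log\int e^{4\phi}\mu\le D(\phi).
\]
A translation and a dilation bring the centre of mass of $e^{4u}dx$ to the centre of the sphere \cite{Her}. Then \eqref{f:GM} gives $D(u-w_\infty)\le2\mathcal O(u)$. In particular $\mathcal O\ge0$, and $\mathcal O(W)\to0$ by Lemma \ref{l:bubble}(iii). By definition,
\[
\J(u)=\mathcal O(u)+\frac12\log\frac{\int e^{4u}}{\int F(u)}-\Big(\F(B_1)+\frac12\log(\pi e)\Big).
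\]
Taking $u=W$ and using Lemma \ref{l:bubble}(i),(ii), we see that the last bracket tends to zero. The other two terms are nonnegative. Hence along our sequence
\begin{equation}\label{f:ratio}
\mathcal O(u)\to0,\qquad\int F(u)\Big/\int e^{4u}\to1 .
\end{equation}

Choose $x_0,R$ minimizing $D(u(x_0+R\,\cdot)-W)$. The minimum exists because $D(W(x_0+R\,\cdot)-W)\to\infty$ as $|x_0|+|\log R|\to\infty$. Replace $u$ by $u(x_0+R\,\cdot)$, and write
\[
u=W+\phi,\qquad\phi=\phi_0+\frac{q\theta}4,\qquad\int\rho\,\phi_0=0 .
\]
Then $D(\phi)\to0$. Also $\nabla\phi$ is orthogonal in $L^2$ to the gradients of $\partial_1W$, $\partial_2W$ and $x\cdot\nabla W$.

By Lemma \ref{l:bubble}, in the variable $y$ the density $e^{4u}/\int e^{4u}$ tends to $\mu$ in $L^1$. So \eqref{f:ratio} forces $F(u)e^{-4u}\to1$ in measure on $\{|y|<1\}$. This implies $4u/q\to1$ in measure there, and hence $\theta\to0$.

\emph{Step 2.} We have $u=(1+\theta)(W+\psi)$, where
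\[
\psi=\frac{\phi_0-\theta(W-q/4)}{1+\theta},\qquad\int\rho\,\psi=0 .
\]
We insert this in \eqref{f:J} and expand $F(W+\psi)$ to second order. The remainder is controlled by \eqref{f:F} and Lemma \ref{l:bubble}(i),(iv). This gives
\[
\J(u)\ge D(\phi)+\frac q2\big(\theta-\log(1+\theta)\big)-\frac1{4\MM}\int F''(W)\psi^2-C\big(D(\phi)^{3/2}+|\theta|^3\big).
\]
Modulo constants, the functions $\partial_lw_\infty$ and $y\cdot\nabla w_\infty$ span the spherical harmonics of degree one. The next eigenvalue of the sphere is $6$. By the orthogonality relations and Lemma \ref{l:bubble},
\[
\frac1\MM\int F''(W)\phi_0^2=16\int\phi_0(\eps y)^2\mu\,dy+o(D(\phi))\le\Big(\frac43+o(1)\Big)D(\phi).
\]
Hence $\MM^{-1}\int F''(W)\psi^2\le2D(\phi)+C\theta^2$, and
\[
\J(u)\ge\frac13D(\phi)+\frac q5\theta^2\ge\frac1q\|\phi\|_*^2 .\qedhere
\]
\end{proof}

We now fix the position and the scale. Let $X_1$ be the affine space of all $u\in X$ which equal $\gamma-\log|x|$ for $|x|\ge1$, for some $\gamma$. Put
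\[
\Theta(x)=\frac x{\sqrt{\eps^2+|x|^2}},\qquad\beta(u)=\frac{\int F(u)\,\Theta}{\int F(u)},\qquad\J_1=\J+|\beta|^2 .
\]
By \eqref{f:F} and Lemma \ref{l:bubble}(i),(iv), the third derivative of $\J_1$ is bounded by $C$ on the ball $\|u-W\|_*\le c$.

\begin{lemma}\label{l:convex}
Let $u\in X_1$.
\begin{itemize}
\item[(i)] If $q^2\J_1(u)+\gamma^2\le c$, then $\|u-W\|_*^2\le C(q^2\J_1(u)+\gamma^2)$.
\item[(ii)] If $\|u-W\|_*\le q^{-3}$, and $\phi\in H^1_{\rm loc}$ equals a constant $\gamma'$ outside $B_1$, then
\[
\J_1''(u)[\phi,\phi]\ge c\,q^{-2}\|\phi\|_*^2-Cq^{-2}\gamma'^2 .
\]
\end{itemize}
\end{lemma}

\begin{proof}
(i) By Lemma \ref{l:stab}, $u(x_0+R\,\cdot)=W+\phi$ with $\|\phi\|_*\le t:=\sqrt{q\J(u)}$. The function $W+\phi$ is positive on part of $B_\eps$, while $u\le0$ outside $B_2$. So $|x_0|\le2+R$. The mean of $\phi$ on the circle of radius $1+3/R$ is then $\gamma-\log R$. Lemma \ref{l:bubble}(iv) gives $|\gamma-\log R|\le Ct\sqrt{q+|\log R|}$, whence
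\[
|\log R|\le C(|\gamma|+t\sqrt q).
\]
Next, $\beta(u)=\MM^{-1}\int F(W)\,\Theta(x_0+Rx)\,dx+O(t)$. The main term is the gradient at $\alpha=x_0/\eps$ of the radial convex function
\[
\alpha\mapsto\MM^{-1}\int F(W)\sqrt{1+|\alpha+Rx/\eps|^2}\,dx .
\]
The Hessian of this function is at least $c$ for $|\alpha|\le1$. Thus $|x_0|/\eps\le C(t+|\beta(u)|)$. Finally, Lemma \ref{l:bubble}(iii),(iv) gives $\|u-W\|_*\le C(t+|x_0|/\eps+|\log R|)$.

(ii) For $u=W$, apply (i) to $W+t\phi$ and let $t\to0$. The general case follows from the bound on the third derivative.
\end{proof}

We shall apply these lemmas through a harmonic splitting. A function $u$ of class $H^1$ on a set containing $B_r$ can be written as $u=z+h$, with $z\in H^1_0(B_r)$ and $h$ harmonic in $B_r$. Then $D(u)=D(z)+D(h)$ and $h(0)=\bar u(r)$. Put
\[
u^\circ=z+h(0)-\log_+(|x|/r)\ \in X .
\]
By direct computation and the interior gradient estimate for $h$,
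\begin{equation}\label{f:split}
\E(u^\circ)=D(z)+2h(0)+\log r,\qquad u\le u^\circ+C\,\frac tr\,\|\nabla h\|_{L^2(B_r)}\ \text{ on }B_t\quad(t\le r/2).
\end{equation}

\subsection{Concentration and choice of the centres}

\begin{lemma}\label{l:conc}
Let $E$ be a bounded open set, $\lambda=\lambda_1(E)$, and $u$ a ground state of $E$. Then:
\begin{itemize}
\item[(i)] $-Cq\le\F(E)-\frac12\log\lambda\le C$;
\item[(ii)] outside some disc of radius $e^{-cq}\lambda^{-1/2}$, the $L^q$ norm of $u$ is at most $\frac12\|u\|_q$.
\end{itemize}
\end{lemma}

\begin{proof}
By scaling let $\lambda=1$. The Sobolev inequality
\begin{equation}\label{f:sob}
\|f\|_{p}\le C\sqrt p\,\|f\|_{H^1(\R^2)}\qquad(p\ge2)
\end{equation}
gives $\Lambda_q(E)\ge c/q$, which is the lower bound in (i).

Let $\varphi\ge0$ be a first eigenfunction with $\sup\varphi=1$, and choose the origin so that $\varphi(0)\ge1-1/q$. Since $\Delta\varphi\ge-1$ in $\R^2$, the mean of $\varphi$ on the disc of radius $e^{-q/4}$ is at least $1-2/q$. Let $\ell=\min\{q/4,\log_+(1/|x|)\}$. Then
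\[
D(\varphi\ell)=\frac1{2\pi}\int\varphi^2(\ell^2+|\nabla\ell|^2)\le\frac q4+C,\qquad
\int F(\varphi\ell)\ge\pi e^{q/2}\Big(1-\frac2q\Big)^q .
\]
This gives the upper bound in (i). In particular $\|u\|_q\ge q/7$, by \eqref{f:EL}.

For (ii), let $\alpha=1/100$ and $f=(u-\alpha q)_+$. By \eqref{f:sob} there is $p=cq$ with $\|u\|_p\le\alpha q/2$, and so $\int f^2\le q^22^{-p}$. Put $t=2^{-p/4}$; then $\|f\|_2/t\to0$. From $\|u-f\|_q^q\le(\alpha q)^{q-2}\int u^2$ we also get $\|u-f\|_q\le\alpha q\le7\alpha\|u\|_q$.

Take a grid of squares of side $t$. In each square take a cutoff $\chi_l$ which equals $1$ on the concentric square of side $t/2$, with $|\nabla\chi_l|\le4/t$. By averaging over translations of the grid, we may assume $\sum\|\chi_lf\|_q^q\ge\frac14\|f\|_q^q$. The numbers $x_l=D(\chi_lf)/D(u)$ have sum at most $1+o(1)$. By minimality of $u$, $\|\chi_lf\|_q^2\le x_l\|u\|_q^2$. Hence
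\[
\tfrac14(1-7\alpha)^q\le\sum_lx_l^{q/2}\le2\max_lx_l^{q/2-1},
\]
and $x_l\ge1-15\alpha$ for some $l$. The corresponding square carries at least the fraction $1-16\alpha$ of $D(u)$.

Let $\chi$ be a cutoff which vanishes on this square and equals $1$ outside the concentric disc of radius $2t$, with $|\nabla\chi|\le1/t$. Then $D(\chi f)\le17\alpha D(u)$. So outside that disc the $L^q$ norm of $u$ is at most $(\sqrt{17\alpha}+7\alpha)\|u\|_q<\frac12\|u\|_q$.
\end{proof}

Let $\Phi:B_1\to\HH$ be conformal with $\Phi(0)=0$. The means of $|\Phi'|^2$ on circles about $0$ are at least $1$, so the test function $W\circ\Phi^{-1}$ gives
\begin{equation}\label{f:dstar}
d_*:=\F(\HH)-\F(B_1)\le0 .
\end{equation}
Since $\HH\subset B_2$, it follows that $|\F(\HH)|\le C$.

Call $E$ \emph{admissible} if $\F(E)\le\F(\HH)+\frac32$ and $\lambda_1(E)\ge q^{-4}$.

\begin{lemma}\label{l:adm}
It is enough to prove Proposition \ref{p:key} for clusters of admissible cells.
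\end{lemma}

\begin{proof}
A cell $E$ contributes $\F(E)-\F(\HH)-\frac12$ to $\mathcal D$. If $\F(E)>\F(\HH)+\frac32$, deleting $E$ lowers $\mathcal D$ by at least $1$.

Suppose that $\lambda=\lambda_1(E)<q^{-4}$. We have $\lambda_2\le3\lambda_1$ for bounded planar domains \cite{PPW}. Applying this to a component of $E$ and taking nodal domains, we find two disjoint open subsets with $\lambda_1\le3\lambda$. By iteration, $E$ contains at least $q^{3/2}$ disjoint open sets with $\lambda_1\le q^3\lambda\le\lambda^{1/4}$. By Lemma \ref{l:conc}(i), each of them contributes at most $\frac1{16}\log\lambda$, while $E$ contributes at least $\frac12\log\lambda-Cq$. So replacing $E$ by these sets also lowers $\mathcal D$ by at least $1$.

By symmetrization, every cell contributes at least $-\frac12\log|E|-C\ge-C|E|$. Thus $\mathcal D\ge-CS$, and after finitely many such operations all cells are admissible. Each operation removes at most one of the original cells. If no cell remains, the final value of $\mathcal D$ is positive. The lemma follows, with $c_{q,\eta}\le1$.
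\end{proof}

By Lemma \ref{l:conc}(ii) we can fix $s=e^{-cq}\ge\eps$ such that, for every ground state $u$ of an admissible set, some disc $B_s(p^0)$ carries all but a fraction $2^{-q}$ of $\int F(u)$.

\begin{lemma}\label{l:centre}
There is an absolute constant $r_0\in(0,\frac14]$ such that every ground state $u$ of an admissible set has a \emph{centre} $p$, meaning that
\begin{equation}\label{f:centre}
\int_{\R^2\setminus B_{3s}(p)}F(u)\le2^{-q}\int F(u),\qquad\int_{B_{r_0}(p)}F(u)\,\Theta(x-p)\,dx=0 .
\end{equation}
Centres belonging to disjoint admissible sets are more than $2r_0$ apart.
\end{lemma}

\begin{proof}
Let $u_1,u_2$ be ground states of disjoint admissible sets, and let $p_1=0$ and $p_2$ satisfy the first condition in \eqref{f:centre}. Put $r=4(|p_2|+3s)$ and split $u_i=z_i+h_i$ in $B_r$. With $t_i=C\|\nabla h_i\|_{L^2(B_r)}$, \eqref{f:split} gives $\int F(u_i)\le2\int F(u_i^\circ+t_i)$. We use $\J(u_i^\circ+t_i)\ge0$ and $D(h_i;B_r)-2t_i\ge-C$. Writing $D_i=D(u_i;\R^2\setminus B_r)$, we obtain
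\[
C\ge\F(E_i)\ge\log\frac1r-2\bar u_i(r)+D_i-C .
\]
If $r$ is small, this implies $D_i\le2\bar u_i(r)$. On $\partial B_r$ we have $u_1u_2=0$, so $\bar u_1\bar u_2$ is minus the mean of $(u_1-\bar u_1)(u_2-\bar u_2)$. By the trace inequality,
\[
\bar u_1\bar u_2\le C\sqrt{D_1D_2}\le2C\sqrt{\bar u_1\bar u_2}.
\]
So one of the $\bar u_i(r)$ is at most $C$, and then $\log(1/r)\le C$. This gives the separation and determines $r_0$.

The last integral in \eqref{f:centre} is a continuous vector field in $p$. On the circle $|p-p^0|=2s$ it points inward, because the inward component of $\Theta(x-p)$ is at least $\frac14$ for $x\in B_s(p^0)$. So it vanishes at some $p\in B_{2s}(p^0)$.
\end{proof}

\subsection{Splitting the energy}
Fix a periodic cluster of admissible cells, with ground states $u_i$, centres $p_i$ and Voronoi polygons $V_i$. When we look at one cell, we put the origin at its centre and drop the index. The disc $B=B_{r_0}$ lies in $V$. Split $\hat u=z+h$ on $V$ with respect to $B$, and let $u^\circ\in X_1$ be the corresponding function. Put
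\[
g=h+\log_+(r_0/|x|),\qquad\gamma=h(0)+\log r_0 .
\]
This $\gamma$ is both the constant of $g$ in \eqref{f:square} and the constant of $u^\circ$ in $X_1$. Define
\[
K=\E(u^\circ)-\frac12\log\int F(u)-\F(B_1),\qquad I=\frac1{2\pi}\int_V|\nabla g-\xi_V|^2,\qquad d=K+I+P+G,
\]
where $G=G(V)$ and $P$ is as in \eqref{f:gap}. Since $D^\circ(g)=D(h)+\log r_0$, \eqref{f:square} and \eqref{f:split} give
\begin{equation}\label{f:KI}
K+I=D(\hat u;V)-\frac12\log\int F(u)-\F(B_1)+2\int_{\partial V}\hat u\,d\sigma_V+\m(V).
\end{equation}
We sum over the cells and use \eqref{f:euler} and \eqref{f:gap}:
\begin{equation}\label{f:total}
\mathcal D\ge\sum_i(d_i-d_*).
\end{equation}
Call a cell \emph{quiet} if $d\le q^{-10}$.

\begin{lemma}\label{l:rough}
Every cell satisfies $K\ge-\vartheta(1+I+G)$. In particular $d\ge-\vartheta$, and quiet cells have $I+P+G\le2q^{-10}$. If a cell is quiet and $|\gamma|\le1/q$, then
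\[
\|u^\circ-W\|_*\le C(q^{-4}+|\gamma|).
\]
\end{lemma}

\begin{proof}
By \eqref{f:square} applied to $\log_+(r_0/|x|)$, and Lemma \ref{l:geo},
\[
\frac1{2\pi}\int_B\Big|\xi_V+\frac x{|x|^2}\Big|^2\le\m(V)-\log r_0\le C+G .
\]
Hence $\|\nabla h\|_{L^2(B)}\le C(1+I+G)$. By \eqref{f:split}, $F(u)=F(\hat u)\le F(u^\circ+t)$ on $B_{3s}$, for some $0\le t\le\vartheta(1+I+G)$. So the ratio $Q=\int F(u^\circ+t)/\int F(u)$ is at least $1-2^{-q}$. The first claim follows from
\[
0\le\J(u^\circ+t)=K+2t-\tfrac12\log Q .
\]
For a quiet cell, the same identity gives $\J(u^\circ+t)\le2q^{-10}$ and $Q\le1+Cq^{-10}$. Therefore $F(u^\circ+t)$ and $F(u)\mathbf 1_B$ differ in $L^1$ by at most $Cq^{-10}\int F(u)$. By \eqref{f:centre}, $|\beta(u^\circ+t)|\le Cq^{-10}$. Now apply Lemma \ref{l:convex}(i).
\end{proof}

At this point we know that $\mathcal D\ge-\vartheta k$. To remove the error, we expand around the true ground state of the hexagon.

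\subsection{Cells close to the regular hexagon}
Let $U$ be a ground state of $\HH$. By the method of moving planes \cite{BN}, it has all the symmetries of $\HH$. Its disc $B_s(p^0)$ must meet $B_s(-p^0)$, so the origin is a centre for $U$.

We mark with a star the objects attached to a cell of the honeycomb, so that $U=z_*+h_*$. Here $P=G=0$, and $K_*+I_*=d_*\le0$ by \eqref{f:KI} and \eqref{f:dstar}. Lemma \ref{l:rough} gives $I_*\le\vartheta$. The function $\omega=g_*-g_0\in H^1_0(\HH)$ is harmonic in $B$, with $D(\omega)=I_*$ and $\omega(0)=\gamma_*$. Thus
\begin{equation}\label{f:omega}
\|\omega\|_{H^1}+|\gamma_*|\le\vartheta,\qquad\|h_*\|_{H^1}\le C,\qquad\|U^\circ-W\|_*\le Cq^{-4}.
\end{equation}

For $v$ near $v^0$, let $V$ be the hexagon with vertices $v$. Let $T_v^{\rm aff}:\HH\to V$ be the map which is linear on each of the six triangles and sends $v^0$ to $v$. Fix a smooth radial function $\zeta$ with $\zeta=0$ on $B_{1/4}$ and $\zeta=1$ outside $B_{1/2}$. Put
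\[
T(x)=T_v(x)=x+\zeta(x)\big(T_v^{\rm aff}(x)-x\big).
\]
This map is bi-Lipschitz from $\HH$ onto $V$, is the identity on $B$, and depends affinely on $v$.

\begin{lemma}\label{l:lip}
We have $\|\xi_V-\nabla(g_0\circ T^{-1})\|_{L^2(V)}\le C|v-v^0|$. For each side $\Sigma$ of $\HH$ and $\varphi\in H^1(\HH)$,
\[
\Big|\int_{T(\Sigma)}\varphi\circ T^{-1}\,d\sigma_V-\int_\Sigma\varphi\,d\sigma_\HH\Big|\le C|v-v^0|\,\|\varphi\|_{H^1}.
\]
\end{lemma}

\begin{proof}
By \eqref{f:square}, the square of the first norm is $2\pi(D^\circ(g_0\circ T^{-1})+\m(V))$. This is a smooth nonnegative function of $v$ which vanishes at $v^0$, so it is $O(|v-v^0|^2)$. For the second bound, multiply $\varphi$ by a fixed cutoff so that it vanishes on $B_{3/4}$. Express both integrals by \eqref{f:green}, change variables, and use the first bound.
\end{proof}

For $z\in H^1_0(B)$, $h\in H^1(\HH)$ harmonic in $B$, and $v$ near $v^0$, define
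\[
\K(z,h,v)=\E(u^\circ)-\frac12\log\int_\HH F(z+h)\det\nabla T_v-\F(B_1)+\bigg|\frac{\int_BF(z+h)\,\Theta}{\int_BF(z+h)}\bigg|^2 .
\]
Here $u^\circ=z+h(0)-\log_+(|x|/r_0)$ is affine in $(z,h)$. Let $\mathcal N$ be the convex set where $\|u^\circ-W\|_*\le q^{-3}$, $\|h-h_*\|_{H^1}\le1$ and $|v-v^0|\le c$.

\begin{lemma}\label{l:hess}
On $\mathcal N$, the second derivative of $\K$ in the direction $(\dot z,\dot h,\dot v)$ is at least
\[
c\,q^{-2}D(\dot z)-Cq^{-2}\big(\|\dot h\|_{H^1}^2+|\dot v|^2\big).
\]
\end{lemma}

\begin{proof}
Measure directions by the norm $\|\dot z+\dot h(0)\|_*+\|\dot h\|_{H^1}+|\dot v|$. By Lemma \ref{l:convex}(ii), it is enough to show that the second derivative of $\K-\J_1(u^\circ)$ is bounded by $\vartheta$.

On $\HH$ we have $z+h=u^\circ+\tilde h$, where $\tilde h=h-h(0)+\log_+(|x|/r_0)$. Near the origin $|\tilde h|\le C|x|$, and $\tilde h$ has an extension with $\|\tilde h\|_*\le C$. The same bounds hold for its variation $\dot h-\dot h(0)$, with a factor $\|\dot h\|_{H^1}$.

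Divide by $\MM$ each integral of $F$ that occurs in $\K$ or in $\J_1$. The region $|x|>\sqrt\eps$ has $\nu$-measure at most $C\eps^{1/4}$. By \eqref{f:F}, Lemma \ref{l:bubble}(i),(iv) and H\"older's inequality, it contributes at most $\vartheta$ to these integrals and to their first two derivatives. In $B_{\sqrt\eps}$ the Jacobian is $1$, and $\tilde h$ and its variations are uniformly $O(\sqrt\eps)$. So corresponding integrals in $\K$ and $\J_1$ differ by at most $\vartheta$, together with their first two derivatives. These derivatives are bounded by $C$, and the integrals in the logarithms and denominators are $1+o(1)$. The claim follows.
\end{proof}

Write $-\Delta U=2\pi\rho_*$. Let $\sigma_*=\frac1{2\pi}|\nabla U|\,ds$ on $\partial\HH$, and put $\tau=\sigma_*-\sigma_\HH$.

\begin{lemma}\label{l:tau}
For each side $\Sigma$ of $\HH$ we have $|\int_\Sigma\varphi\,d\tau|\le\vartheta\|\varphi\|_{H^1(\HH)}$. Moreover $\tau\ge-\vartheta\,\sigma_\HH$.
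\end{lemma}

\begin{proof}
As in the previous proof, $\int_{\HH\setminus B_{\sqrt\eps}}\rho_*|\phi|\le\vartheta\|\phi\|_*$ for all $\phi$. We may assume that $\varphi=0$ on $B_{3/4}$. Let $\Delta$ be the triangle with base $\Sigma$. By symmetry, $U$ and $g_0$ have zero normal derivative on its other sides, and $U-g_0=\omega$ outside $B$. Hence
\[
\int_\Sigma\varphi\,d\tau=\int_\Delta\rho_*\varphi-\frac1{2\pi}\int_\Delta\nabla\omega\cdot\nabla\varphi ,
\]
which gives the first bound. In particular $\int\rho_*=\sigma_*(\partial\HH)\ge1-\vartheta$, and so $\int_{B_{\sqrt\eps}}\rho_*\ge1-\vartheta$. The measure $\sigma_*$ is the integral against $\rho_*(x)\,dx$ of the harmonic measure at $x$. The second bound now follows from Harnack's inequality.
\end{proof}

For a quiet cell, choose the rotation given by Lemma \ref{l:geo}, and put
\begin{gather*}
\varphi=h\circ T-h_*=g\circ T-g_0-\omega,\\
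I'=\frac1{2\pi}\int_V|\nabla g-\xi_V-\nabla(\omega\circ T^{-1})|^2,\qquad d'=I'+P+G .
\end{gather*}
On $\partial\HH$ we have $\varphi=\hat u\circ T$. By Lemmas \ref{l:geo}, \ref{l:rough} and \ref{l:lip},
\begin{equation}\label{f:grad}
\|\nabla\varphi\|_2^2+|v-v^0|^2\le Cd',\qquad d'\le Cq^{-10}.
\end{equation}

\begin{lemma}\label{l:local}
If a cell is quiet and $\|\varphi\|_{H^1}\le q^{-4}$, then
\begin{equation}\label{f:local}
d-d_*\ge d'-2\int_{\partial\HH}\varphi\,d\tau+c\,q^{-2}D(z-z_*)-Cq^{-2}\big(\|\varphi\|_{H^1}^2+G\big).
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: the part of $u$ outside $V$.} Let $\psi\ge0$ be an extension of $|\varphi|\circ T^{-1}$ with $\|\psi\|_{H^1(\R^2)}\le C\|\varphi\|_{H^1}$. Since $u\le\psi$ on $\partial V$, the function $f=(u-\psi)_+\mathbf 1_{\R^2\setminus V}$ belongs to $H^1_0(E)$. Let $\Lambda=\Lambda_q(E)$, and let $Y\le\frac12\|u\|_q$ be the $L^q$ norm of $u$ outside $V$. Testing \eqref{f:EL} with $f$ gives
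\[
\|\nabla f\|_2^2\le\|\nabla\psi\|_2\|\nabla f\|_2+\tfrac12\Lambda Y\|f\|_q .
\]
Together with $\sqrt\Lambda\|f\|_q\le\|\nabla f\|_2$ and $Y\le\|f\|_q+\|\psi\|_q$, this yields
\[
Y\le2\Lambda^{-1/2}\|\nabla\psi\|_2+2\|\psi\|_q .
\]
By \eqref{f:EL}, $\|u\|_q=(\pi q/2\Lambda)^{1/2}\ge q/7$. So \eqref{f:sob} gives $Y\le\|\varphi\|_{H^1}\|u\|_q$. The fraction of $\int F(u)$ outside $V$ is therefore at most $\|\varphi\|_{H^1}^q$. The last term of $\K$ vanishes by \eqref{f:centre}, and we get
\[
K\ge\K(z,h\circ T,v)-\vartheta\|\varphi\|_{H^1}^2 .
\]

\emph{Step 2: expansion of $K$.} We have $|\gamma|=|\varphi(0)+\gamma_*|\le Cq^{-4}$. By Lemma \ref{l:rough} and \eqref{f:omega}, both $(z,h\circ T,v)$ and $(z_*,h_*,v^0)$ lie in $\mathcal N$. At the second point $\K=K_*$, and $\partial_z\K=0$ by the equation for $U$. Since $\varphi$ is harmonic in $B$, $\int\nabla U\cdot\nabla\varphi=\int\nabla g_*\cdot\nabla\varphi$. Green's formula for $g_0$ and $U$ then gives
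\[
\partial_h\K[\varphi]=2\varphi(0)-2\int\rho_*\varphi=-\frac1\pi\int\nabla\omega\cdot\nabla\varphi-2\int\varphi\,d\tau .
\]
By Lemma \ref{l:hess}, with the linear form $L_1=\partial_v\K$,
\begin{multline*}
K\ge K_*-\frac1\pi\int\nabla\omega\cdot\nabla\varphi-2\int\varphi\,d\tau+L_1(v-v^0)\\
+c\,q^{-2}D(z-z_*)-Cq^{-2}\big(\|\varphi\|_{H^1}^2+|v-v^0|^2\big).
\end{multline*}

\emph{Step 3: expansion of $I$.} Let $\mathbb A_v=(\det\nabla T)\,\nabla T^{-1}(\nabla T^{-1})^{\top}$, where $\nabla T^{-1}$ is the inverse matrix. This field is smooth in $v$. It is the identity on $B$, and everywhere if $v=v^0$. By \eqref{f:green}, $\frac1\pi\int\xi_V\cdot\nabla(\omega\circ T^{-1})=2\omega(0)$. Hence
\[
I-I'=\frac1\pi\int_\HH\mathbb A_v\nabla(g_*+\varphi)\cdot\nabla\omega-2\omega(0)-\frac1{2\pi}\int_\HH\mathbb A_v\nabla\omega\cdot\nabla\omega .
\]
For $\varphi=0$ and $v=v^0$ the right side is $I_*$. By \eqref{f:omega}, with a linear form $L_2$,
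\[
I\ge I'+I_*+\frac1\pi\int\nabla\omega\cdot\nabla\varphi+L_2(v-v^0)-\vartheta\big(\|\varphi\|_{H^1}^2+|v-v^0|^2\big).
\]
Adding this to Step 2, we obtain \eqref{f:local} with the extra term $L(v-v^0)$ on the right, where $L=L_1+L_2$.

\emph{Step 4: $L=0$.} The form $L$ depends only on $U$, and it is invariant under the symmetries of $\HH$. So it is a multiple of $\dot v\mapsto v^0\cdot\dot v$. Keep $q$ fixed and apply the inequality just obtained to the honeycomb dilated by $1+t$, with $t$ small. For its cells $K+I=d_*$, by \eqref{f:KI}. Also $\varphi$ vanishes on $\partial\HH$, $\|\varphi\|_{H^1}=O(t)$ and $G=O(t^2)$. Thus $tL(v^0)\le O(t^2)$ for both signs of $t$, and $L=0$.
\end{proof}

\subsection{Conclusion}
Two things remain: to control the mean of $\varphi$, which \eqref{f:grad} does not see, and to cancel the terms $\int\varphi\,d\tau$.

Let two quiet cells $i,j$ have a common Voronoi side $\Sigma$. Carry $\sigma_\HH$ and $\tau$ from a side of $\HH$ to $\Sigma$ by an affine map, and call the results $\sigma_\Sigma$ and $\tau_\Sigma$. By symmetry they do not depend on the side or on the map. Since $\hat u_i+\hat u_j\le0$, Lemma \ref{l:lip} gives
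\begin{equation}\label{f:edge}
\int_\Sigma|\hat u_i+\hat u_j|\,d\sigma_\Sigma\le P_i+C\sqrt{G_i}\,\|\varphi_i\|_{H^1}+C\sqrt{G_j}\,\|\varphi_j\|_{H^1}.
\end{equation}

Suppose that three quiet cells, labelled $1,2,3$, have pairwise adjacent Voronoi polygons. Let $b_i$ be the mean of $\varphi_i$. By \eqref{f:grad}, \eqref{f:edge} and the trace inequality,
\[
|b_i+b_j|\le C\sum_{l=1}^3\sqrt{d_l'}+Cq^{-5}\sum_{l=1}^3|b_l|\qquad(i\ne j).
\]
Three numbers are controlled by their pairwise sums. Hence
\begin{equation}\label{f:pin}
\sum_{l=1}^3\|\varphi_l\|_{H^1}^2\le C\sum_{l=1}^3d_l'\le Cq^{-10}.
\end{equation}

Call a cell \emph{good} if it is quiet and its six Voronoi neighbours are quiet. The centres of the neighbours of a quiet cell are the reflections of its centre in the six sides. So, up to $O(q^{-5})$, they form a regular hexagon of fixed size around it. Let $j,l$ be consecutive neighbours of a good cell. Then $j$ has a neighbour whose centre is within $O(q^{-5})$ of $p_l$, and by Lemma \ref{l:centre} this neighbour is $l$. Thus each good cell belongs to a triple satisfying \eqref{f:pin}, and Lemma \ref{l:local} applies to it.

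In one period, let $N$ be the number of cells that are not quiet, and $N'$ the number of quiet cells that are not good. A cell of the second kind has a neighbour of the first kind at bounded distance. Since the centres are separated, $N'\le CN$. By \eqref{f:pin},
\begin{equation}\label{f:sumphi}
\sum_{\rm good}\|\varphi_i\|_{H^1}^2\le C\sum_{\rm good}d_i'+Cq^{-10}N' .
\end{equation}

We now add \eqref{f:local} over the good cells. By Lemma \ref{l:tau} and \eqref{f:edge}, a side shared by two good cells contributes
\[
-2\int_\Sigma(\hat u_i+\hat u_j)\,d\tau_\Sigma\ge-\vartheta\int_\Sigma|\hat u_i+\hat u_j|\,d\sigma_\Sigma
\ge-\vartheta\big(d_i'+d_j'+\|\varphi_i\|_{H^1}^2+\|\varphi_j\|_{H^1}^2\big).
\]
The good cells have at most $6N'$ other sides, and each contributes at least $-\vartheta$. By \eqref{f:dstar} and Lemma \ref{l:rough}, we have $d-d_*\ge-\vartheta$ for every cell, and $d-d_*\ge q^{-10}$ if the cell is not quiet. So \eqref{f:total} and \eqref{f:sumphi} give
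\[
\mathcal D\ge\sum_{\rm good}\Big(\frac12d_i'+c\,q^{-2}D(z_i-z_*)\Big)+q^{-10}N-Cq^{-12}N' .
\]

For large $q$ the last two terms add up to at least $c\,q^{-10}(N+N')$. We have $\hat u_i\circ T_i-U=(z_i-z_*)+\varphi_i$. Using \eqref{f:grad} and \eqref{f:sumphi} again, we conclude that
\[
N+N'+\sum_{\rm good}\Big(\|\hat u_i\circ T_i-U\|_{H^1}^2+|v_i-v^0|^2\Big)\le Cq^{10}\,\mathcal D .
\]
Finally, $U>0$ in $\HH$, while $\hat u_i\le0$ outside $E_i$. So a good cell counted by $N_\eta$ contributes to the last sum at least a positive amount depending only on $q$ and $\eta$. This proves Proposition \ref{p:key}.\qed

\section{Appendix}

The following computation is essentially that of \cite{Sol}. The series for $\delta$ also appears in \cite[Section 3]{Li}.

\begin{lemma}\label{l:triangle}
Let $\Delta$ have angle $\pi a$ at the origin and base angles $\pi b,\pi b'$. Then $\nabla g_\Delta+x/|x|^2$ is square integrable and is bounded near $0$, and $\nabla g_\Delta$ is square integrable along the base. Moreover
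\[
|\Delta|=\frac\pi2\,a\,\varrho^2\,e^{\delta(a)+\mathsf s},\qquad
\delta(a)=\sum_{m\ge3\ {\rm odd}}\frac{2-2^{2-m}}m\,\zeta(m)\,a^m,\qquad\mathsf s\ge\frac a2(b-b')^2,
\]
where $\zeta$ is the Riemann zeta function, and $\mathsf s=0$ if $b=b'$.
\end{lemma}

\begin{proof}
Up to a similarity, $\Delta$ is the image of the upper half-plane under $Z\mapsto\int_0^Zt^{a-1}(1-t)^{b-1}dt$, and the base corresponds to $[1,\infty]$. The function $g_\Delta$ corresponds to $a$ times the Green function of $\mathbb C\setminus[1,\infty)$ with pole $0$. That Green function is $\log(4/|Z|)+O(|Z|)$, so $\varrho=4^a/a$. The integrability statements follow because $|Z|\asymp|x|^{1/a}$ at the origin, and $g_\Delta$ vanishes at the other two vertices with exponents $\frac1{2b},\frac1{2b'}>\frac12$.

The sides meeting at $0$ have lengths $\mathrm B(a,b)$ and $\mathrm B(a,b')$. Put $f(t)=\log(\Gamma(t)/\Gamma(a+t))$. By the reflection formula,
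\[
\frac{2|\Delta|}{\pi a\varrho^2}=\frac{\Gamma(1+a)}{16^a\,\Gamma(1-a)}\,e^{f(b)+f(b')}.
\]
On $(0,1-a)$ we have $f''(t)\ge t^{-2}-(a+t)^{-2}\ge2a$. This gives the bound for $\mathsf s=f(b)+f(b')-2f(\frac{1-a}2)$. The formula for $\delta$ follows from
\begin{align*}
\log\frac{\Gamma(1+a)}{\Gamma(1-a)}&=-2\gamma_Ea-2\sum_{m\ge3\ {\rm odd}}\frac{\zeta(m)}ma^m,\\
f\Big(\frac{1-a}2\Big)&=(\gamma_E+2\log2)\,a+2\sum_{m\ge3\ {\rm odd}}\frac{(1-2^{-m})\zeta(m)}ma^m,
\end{align*}
where $\gamma_E$ is Euler's constant.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:bubble}]
The Pohozaev identity for \eqref{f:EL} gives $W'(1)=-1$. So the continuation is $C^1$, $-\Delta W=2\pi\rho$ in $\R^2$, and $\int\rho=1$. The equality $\int\rho W=q/4$ follows from $tF'(t)=qF(t)$.

Choose $\eps$ so that $f=qw/W(0)$ solves
\[
-\Delta f=8(1+f/q)_+^{q-1},\qquad f(0)=0 .
\]
By continuous dependence for this radial equation, $f\to4w_\infty$ in $C^1_{\rm loc}$. The function $-rf'(r)$ is nondecreasing, and at $r=3$ it tends to $3.6$. Hence $f\le C-3.5\log(1+r)$. Since $(1+f/q)_+^{q-1}\le e^{(1-1/q)f}$, dominated convergence gives $q/W(0)=\lim_{r\to\infty}(-rf')\to4$. Also $-rw'\le1$. Therefore $w\to w_\infty$ locally uniformly, and
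\[
-C-\log(1+r)\le w\le C-\tfrac45\log(1+r),\qquad0\le-\Delta w\le C(1+r)^{-3}.
\]
Taking $r=1/\eps$ gives the bounds on $\eps$. Moreover $W(0)-q/4=\int\rho\,(W(0)-W)=O(1)$.

We have $F^{(m)}(t)e^{-4t}\to4^m$ when $t-q/4$ stays bounded. With \eqref{f:F} this gives $\MM\sim\pi\eps^2e^{4W(0)}$, and (i) and (ii) follow. The gradients in (iii) tend to zero pointwise. They are bounded by $C(1+r)^{-2}$, because $(rw')'=r\Delta w$ and $rw'\to-1$ at infinity. This proves (iii).

For (iv), suppose first that $\bar\phi(\eps)=0$ and $\|\nabla\phi\|_2\le1$. The Cauchy--Schwarz inequality gives $|\bar\phi(t)|\le\sqrt{\log(t/\eps)}$. By Trudinger's inequality, the mean of $e^{L|\phi|}$ is at most $C_L$ on $\{|y|<1\}$, and at most $C_Le^{L\sqrt n}$ on $\{2^n<|y|<2^{n+1}\}$. This annulus has $\nu$-measure at most $C2^{-n/2}$, so $\int e^{L|\phi|}d\nu\le C_L$. Since $\rho\,dx\le C\,d\nu$, we get $|\int\rho\,\phi-\bar\phi(\eps)|\le C\|\nabla\phi\|_2$ for every $\phi$. This proves (iv).
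\end{proof}

\end{document}
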